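\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{$\SU(N)$ Hubbard models and Lieb's two theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend both of Lieb's theorems on the Hubbard model from two flavours to any even number $N$ of flavours. For attractive interaction on a connected graph, with an even number of particles, the ground states form a single antisymmetric $\SU(N)$-multiplet. For repulsive interaction on a connected bipartite graph with parts $A$ and $B$, at half filling, they form a single multiplet whose Young diagram is a rectangle with $N/2$ rows and $\big||A|-|B|\big|$ columns. Both uniqueness statements fail for every odd $N$. For even $N$ we also obtain a Lieb--Mattis ordering of energy levels in any dimension, ferrimagnetic long-range order, and Wigner's supermultiplet rule for even--even nuclei with a negative definite, $\SU(4)$-invariant pair potential.
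\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

The model which Hubbard \cite{hubbard} proposed in 1963 for electrons in a narrow band has two ingredients: particles hop along the edges of a graph, and they interact when they occupy the same site. In 1989, Lieb \cite{lieb} proved two theorems about its ground state which hold in every dimension and for every strength of the coupling. The first says that, for attractive interaction and an even number of electrons, the ground state is a unique singlet. The second says that, for repulsive interaction on a bipartite graph $A\cup B$ at half filling, the ground states form one multiplet of spin $\frac12\big||A|-|B|\big|$. Shen, Qiu and Tian \cite{sqt} deduced from the latter that unbalanced lattices are ferrimagnetic. Lieb's method, \emph{spin reflection positivity}, regards a wave function as a matrix whose rows refer to the up-spins and whose columns refer to the down-spins; see \cite{shen,tian} for surveys.

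Replacing the two spin states by $N$ \emph{flavours} gives the $\SU(N)$ Hubbard model. For $N=4$ the symmetry goes back to Wigner's theory of nuclear supermultiplets \cite{wigner}. The model is also realised by alkaline-earth-like atoms in optical lattices \cite{gorshkov,taie}. There the flavours are the states of a half-integer nuclear spin, so their full number is even: $N=6$ for $^{173}$Yb and $N=10$ for $^{87}$Sr.

What becomes of Lieb's theorems for $N>2$ has been known only in special cases. On an open chain, Hakobyan \cite{hakobyan} determined the ground state and ordered the energy levels by a Perron--Frobenius argument, extending work of Lieb and Mattis \cite{lm1}. That argument depends on the particles being unable to pass each other. For general graphs the closest result is due to Yoshida and Katsura \cite{yk}. They point out that Lieb's method does not apply in its original form when $N\geq3$, and use Majorana reflection positivity instead. They treat the attractive model on a bipartite graph at the particle--hole symmetric point, and show that it has at most two ground states in the whole Fock space, all singlets. This leaves out other particle numbers, non-bipartite graphs, and the repulsive model. For attractive fermions with even $N$, Chen, Lee and Sch\"afer \cite{cls} and Lee \cite{lee} compared the energies at different particle numbers, but did not determine the multiplet. The $\SU(N)$ versions of Nagaoka and flat-band ferromagnetism \cite{kt,tk} concern other fillings, and the repulsive $\SU(3)$ model on the Lieb lattice has been studied in a mean-field approximation \cite{nzz}. To our knowledge, Lieb's second theorem has not been extended to general bipartite graphs for any $N>2$.

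Here we prove both theorems for all even $N$ and show that both fail for all odd $N$. We divide the flavours into two blocks of size $M=N/2$, as one does to avoid the sign problem in Monte Carlo simulations (see e.g.\ \cite{wz}), and reflect one block onto the other. For $M>1$ the matrices which then arise act reducibly, because each block keeps a $\Un(M)$-symmetry, and Lieb's uniqueness argument breaks down. We use \emph{Howe duality}, the Fock space counterpart of Schur--Weyl duality, to find the irreducible pieces. Reflection positivity then gives an inequality between the lowest energies of three Young diagrams for each non-zero Littlewood--Richardson coefficient (Proposition \ref{prop:key}). The solution of Horn's problem supplies enough non-zero coefficients to locate the ground state and to order the levels above it.

Theorems \ref{thm:att} and \ref{thm:rep} describe the ground states and Proposition \ref{prop:odd} deals with odd $N$. Theorem \ref{thm:order} gives the ordering of levels, Theorem \ref{thm:ferri} concerns correlations, and Theorem \ref{thm:wigner} carries the ordering over to the continuum.

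\subsection{Ground states}

Let $\Lambda$ be a set of $L\geq2$ sites, and let $\cF$ be the Fock space of fermion operators $c_{x,\sigma}$, where $x\in\Lambda$ and $1\leq\sigma\leq N$. Put
\[
T_{xy}=\sum_{\sigma=1}^N c^*_{x,\sigma}c_{y,\sigma},\quad n_x=T_{xx},\qquad
S_x^{\sigma\tau}=c^*_{x,\sigma}c_{x,\tau},\quad S^{\sigma\tau}=\sum_{x\in\Lambda}S_x^{\sigma\tau}.
\]
Given real symmetric matrices $t$ and $U$, the Hamiltonian is
\begin{equation}\label{eq:H}
H=\sum_{x,y\in\Lambda}t_{xy}T_{xy}+\sum_{x,y\in\Lambda}U_{xy}\big(n_x-\tfrac N2\big)\big(n_y-\tfrac N2\big).
\end{equation}
We always assume that the graph with edges $\{x,y\}$, for $x\neq y$ and $t_{xy}\neq0$, is connected. There are two cases.
\begin{itemize}
\item In the \emph{attractive model}, $U$ is negative definite.
\item In the \emph{repulsive model}, $U$ is positive definite, and $\Lambda$ is a disjoint union $A\cup B$ such that $t_{xy}=0$ whenever $x$ and $y$ lie in the same part. We take $|A|\geq|B|$, and set $\eps_x=1$ on $A$ and $\eps_x=-1$ on $B$.
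\end{itemize}
The Hubbard model proper has diagonal $U$. Its interaction is often written with $n_x(n_x-1)$. In the attractive model this only changes the $t_{xx}$. For $U$ a multiple of the identity, it changes $H$ by a constant at each particle number.

The $S^{\sigma\tau}$ generate an action of $\Un(N)$ which commutes with $H$. A \emph{multiplet of type $\la$} is an irreducible subspace of $\cF$ with highest weight $\la$. The types which occur form the set
\[
\cP_N=\{\la=(\la_1,\dotsc,\la_N)\in\mathbb Z^N:\ L\geq\la_1\geq\dotsb\geq\la_N\geq0\},
\]
and the particle number in such a multiplet is $|\la|=\sum_\sigma\la_\sigma$. We regard $\la$ as a Young diagram. Deleting its columns of height $N$ gives the diagram for $\SU(N)$.

\begin{theorem}\label{thm:att}
Let $N$ be even, and consider the attractive model with an even number $n\leq NL$ of particles. Write $n=qN+r$ with $0\leq r<N$. Then the ground states form a single multiplet, isomorphic to $\bigwedge^r\CC^N$ as a representation of $\SU(N)$. In particular, if $N$ divides $n$, the ground state is unique and is a singlet.
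\end{theorem}

\begin{theorem}\label{thm:rep}
Let $N$ be even. Then the ground states of the repulsive model in $\cF$ form a single multiplet, of type
\begin{equation}\label{eq:mu0}
\mu^0=\big(\underbrace{|A|,\dotsc,|A|}_{N/2},\underbrace{|B|,\dotsc,|B|}_{N/2}\big).
\end{equation}
They thus have $NL/2$ particles, and their $\SU(N)$-diagram is the rectangle with $N/2$ rows and $|A|-|B|$ columns. If $|A|=|B|$, the ground state is unique and is a singlet.
\end{theorem}

For $N=2$ these are Lieb's theorems. When $|A|=|B|$, the theorem of Yoshida and Katsura allows one or two ground states, with $N|A|$ particles. Theorem \ref{thm:att} shows that for even $N$ there is exactly one. The next result shows that the parity assumption on $N$ is needed in both theorems.

\begin{proposition}\label{prop:odd}
Let $N$ be odd. Let $\Lambda$ be the $\ell\times\ell$ square grid with $\ell\equiv2\pmod4$, with constant nearest-neighbour hopping, and let $U$ be any real multiple of the identity. Then every eigenspace of $H$ at particle number $NL/2$ contains at least two multiplets.
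\end{proposition}

In this example $|A|=|B|$, and the particle number is even and divisible by $N$. The parity assumption on $n$ in Theorem \ref{thm:att} is also needed for uniqueness: one particle on a triangle with positive hopping has two ground state multiplets. We do not determine the type of the ground state when $n$ or $N$ is odd.

\subsection{Ordering of energy levels}

From now on $N=2M$, except in Section \ref{sec:odd}. Let $E(\la)$ be the lowest eigenvalue of $H$ on the sum of all multiplets of type $\la$. Recall that $\la$ \emph{dominates} $\mu$, written $\la\trianglerighteq\mu$, if $|\la|=|\mu|$ and $\la_1+\dots+\la_j\geq\mu_1+\dots+\mu_j$ for all $j$. We call $\mu\in\cP_N$ \emph{paired} if
\begin{itemize}
\item in the attractive model, $\mu_{2i-1}=\mu_{2i}$ for $1\leq i\leq M$;
\item in the repulsive model, $\mu_i+\mu_{N+1-i}=L$ for $1\leq i\leq M$, and $\mu_M\geq|A|$.
\end{itemize}

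\begin{theorem}\label{thm:order}
In either model, let $\mu$ be paired. Then exactly one multiplet of type $\mu$ has energy $E(\mu)$, and
\[
E(\la)>E(\mu)\qquad\text{for all $\la\in\cP_N$ with $\la\trianglerighteq\mu$, $\la\neq\mu$.}
\]
\end{theorem}

So the ``pouring principle'' of \cite{lm1} holds in every dimension when the lower diagram is paired. For $N=2$, the repulsive case is the ordering by total spin familiar from antiferromagnets \cite{lm2}; see \cite{shen,bcf} for the Hubbard model.

As an example, take the repulsive model with $|A|=|B|$. Every $\la\neq\mu^0$ with $|\la|=NL/2$ dominates the paired diagram $(\frac L2+1,\frac L2,\dotsc,\frac L2,\frac L2-1)$. Hence the non-singlet states of lowest energy at half filling form exactly one copy of the adjoint representation.

\subsection{Correlations and ferrimagnetism}

The $\SU(N)$ spin correlation is
\[
\mathbf S_x\cdot\mathbf S_y=\sum_{\sigma,\tau=1}^NS_x^{\sigma\tau}S_y^{\tau\sigma}-\frac{n_xn_y}N .
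\]
This operator commutes with $\Un(N)$. By Theorem \ref{thm:rep} and Schur's lemma, it has the same expectation $\langle\mathbf S_x\cdot\mathbf S_y\rangle$ in all ground states of the repulsive model. The following extends the theorem of \cite{sqt}.

\begin{theorem}\label{thm:ferri}
In the repulsive model, $\eps_x\eps_y\langle\mathbf S_x\cdot\mathbf S_y\rangle>0$ for all $x,y\in\Lambda$. Moreover, with $s=|A|-|B|$,
\begin{equation}\label{eq:ferri}
\sum_{x,y}\eps_x\eps_y\langle\mathbf S_x\cdot\mathbf S_y\rangle
>\sum_{x,y}\langle\mathbf S_x\cdot\mathbf S_y\rangle=\frac N4\,s(s+N).
\end{equation}
\end{theorem}

If $s$ is proportional to $L$, both sums are at least a constant times $L^2$. On the Lieb lattice, for instance, $s=L/3$, so uniform and staggered long-range order coexist for every strength of the repulsion and every even $N$.

\subsection{Wigner's supermultiplets}

Finally, consider $n$ fermions in $\RR^d$ with $N$ flavours and Hamiltonian
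\begin{equation}\label{eq:cont}
\sum_{j=1}^n\big(-\Delta_j+v(z_j)\big)+\sum_{1\leq j<k\leq n}w(z_j-z_k).
\end{equation}
Here $v$ and $w$ are real and locally integrable, and $w$ is even and negative definite:
\begin{equation}\label{eq:negdef}
\iint g(z)w(z-z')g(z')\,dz\,dz'\leq0\qquad\text{for all real }g\in C_c^\infty(\RR^d).
\end{equation}
Attractive Yukawa and Gaussian potentials are examples. For a partition $\la$ of $n$ with at most $N$ parts, let $E_{\mathrm c}(\la)\in[-\infty,\infty)$ be the infimum of the energy over unit vectors of type $\la$ in the algebraic exterior power $\bigwedge^n(C_c^\infty(\RR^d)\otimes\CC^N)$. When this space is a form core for \eqref{eq:cont}, $E_{\mathrm c}(\la)$ is the bottom of the spectrum in the sector $\la$.

\begin{theorem}\label{thm:wigner}
If $\mu_{2i-1}=\mu_{2i}$ for $1\leq i\leq M$, and $\la\trianglerighteq\mu$, then $E_{\mathrm c}(\la)\geq E_{\mathrm c}(\mu)$.
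\end{theorem}

Take $N=4$, the flavours being the two spin states of the neutron and of the proton. Suppose the two species have $2k$ and $2l$ particles, with $k\geq l$. A multiplet containing such a state has a weight which majorises $(k,k,l,l)$, so its type dominates $(k,k,l,l)$. The lowest energy is therefore $E_{\mathrm c}(k,k,l,l)$. This is Wigner's rule for the favoured supermultiplet of an even--even nucleus; see \cite{wigner} and \cite[Table 1]{vip}.

\section{Two blocks of flavours}\label{sec:blocks}

The aim of this section is Proposition \ref{prop:key}. For a matrix $m$ indexed by $\Lambda$, write $T(m)=\sum_{x,y}m_{xy}T_{xy}$. With Theorem \ref{thm:wigner} in mind, throughout Sections \ref{sec:blocks} and \ref{sec:order} we allow the \emph{attractive} Hamiltonian to contain an additional term
\begin{equation}\label{eq:extra}
-\sum_kT(m^{(k)})^2,
\end{equation}
where the $m^{(k)}$ are finitely many real symmetric matrices.

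\subsection{Howe duality}

The $T_{xy}$ define a representation of $\mathfrak{gl}_L$ on $\cF$ which commutes with $\Un(N)$. Skew Howe duality \cite[Theorem 4.1.1]{howe} states that
\begin{equation}\label{eq:howe}
\cF\cong\bigoplus_{\la\in\cP_N}R_\la\otimes V_\la .
\end{equation}
Here $R_\la$ is the irreducible $\Un(N)$-module with highest weight $\la$, and $V_\la$ is the irreducible $\mathfrak{gl}_L$-module whose highest weight is the transposed diagram. In particular, the $V_\la$ are pairwise inequivalent. Being a polynomial in the $T_{xy}$, the Hamiltonian acts only on the factors $V_\la$, and $E(\la)$ is its lowest eigenvalue on $V_\la$. (This decomposition also underlies the numerical method of \cite{bn}.)

Let $\Un(M)\times\Un(M)$ act on the first $M$ and the last $M$ flavours. For $\alpha,\beta\in\cP_M$, let $\cF_{\alpha,\beta}\subseteq\cF$ be the space of highest weight vectors of weight $(\alpha,\beta)$ for this subgroup. The multiplicity of $R_\alpha\otimes R_\beta$ in $R_\la$ is the Littlewood--Richardson coefficient $c^\la_{\alpha,\beta}$; see \cite[Chapter I, \S5]{macdonald}. Hence
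\begin{equation}\label{eq:branch}
\cF_{\alpha,\beta}\cong\bigoplus_{\la\in\cP_N}c^\la_{\alpha,\beta}\,V_\la ,
\end{equation}
compatibly with the action of $H$.

We also need the duality for a single block. Let $\cG$ be the Fock space of fermion operators $f_{x,i}$, where $x\in\Lambda$ and $1\leq i\leq M$, with vacuum $|0\rangle$. Put
\[
X_{xy}=\sum_{i=1}^Mf^*_{x,i}f_{y,i},\qquad q_x=X_{xx}-\tfrac M2,\qquad K=\sum_{x,y}t_{xy}X_{xy},
\]
and $s^{ij}=\sum_xf^*_{x,i}f_{x,j}$. For $\alpha\in\cP_M$, let
\[
\cG_\alpha=\{\xi\in\cG:\ s^{ii}\xi=\alpha_i\xi\text{ for all }i,\ s^{ij}\xi=0\text{ for }i<j\}.
\]
By \eqref{eq:howe} with $M$ in place of $N$, the spaces $\cG_\alpha$ are irreducible and pairwise inequivalent under the $X_{xy}$. Connectivity of the graph enters only through the following lemma.

\begin{lemma}\label{lem:generate}
For $x\neq y$, the operator $X_{xy}$ lies in the Lie algebra generated by the operators $q_z$ and $[q_z,K]$, $z\in\Lambda$.
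\end{lemma}

\begin{proof}
We have $[q_z,X_{xy}]=(\delta_{zx}-\delta_{zy})X_{xy}$. For $x\neq y$ this gives
\[
[q_x,[q_y,K]]=-t_{xy}(X_{xy}+X_{yx}),\qquad [q_x,X_{xy}+X_{yx}]=X_{xy}-X_{yx},
\]
which proves the claim when $t_{xy}\neq0$. In general, join $x$ to $y$ by a simple path and use $[X_{xz},X_{zy}]=X_{xy}$ for distinct $x,y,z$.
\end{proof}

\subsection{States as matrices}

We give each flavour $i\leq M$ a partner $\bar\imath>M$, and define new fermion operators. In both models $a_{x,i}=c_{x,i}$, while
\[
\begin{array}{lll}
\bar\imath=M+i,& b_{x,i}=c_{x,\bar\imath}&\text{(attractive model)},\\[2pt]
\bar\imath=N+1-i,\quad& b_{x,i}=\eps_xc^*_{x,\bar\imath}\quad&\text{(repulsive model)}.
\end{array}
\]
Let $\Omega$ be a unit vector annihilated by all $a_{x,i}$ and $b_{x,i}$. In the attractive model it is the vacuum. In the repulsive model it has the first block empty and the second block full. For $\beta\in\cP_M$, put $\beta^\sharp=\beta$ in the attractive model, and $\beta^\sharp=(L-\beta_M,\dotsc,L-\beta_1)$ in the repulsive model.

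We identify $\cF$ with $\End(\cG)$, equipped with the inner product $\tr(W^*W')$, through the unitary map
\begin{equation}\label{eq:ident}
a^*_{p_1}\dotsm a^*_{p_k}\,b^*_{r_l}\dotsm b^*_{r_1}\Omega\ \longmapsto\
f^*_{p_1}\dotsm f^*_{p_k}|0\rangle\langle0|f_{r_l}\dotsm f_{r_1},
\end{equation}
where the indices belong to $\Lambda\times\{1,\dotsc,M\}$. The operator $a^*_pa_r$ acts on the left-hand side by replacing $a_r^*$ with $a_p^*$, and similarly for $b$. Therefore
\begin{equation}\label{eq:rules}
a^*_pa_r:\ W\mapsto f_p^*f_r\,W,\qquad b_p^*b_r:\ W\mapsto W\,f_r^*f_p .
\end{equation}
For $u\in\RR^\Lambda$ write $a_i^*(u)=\sum_xu(x)a^*_{x,i}$, and likewise for the other fermion operators. A product $a_i^*(u)b_i^*(u)$ commutes with all $a_p^*$ and $b_p^*$, so such products can be nested inside one another. By \eqref{eq:ident}, for real vectors $u_1,\dotsc,u_k$,
\begin{equation}\label{eq:pairs}
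\prod_{j=1}^k\big(a^*_{i_j}(u_j)b^*_{i_j}(u_j)\big)\,\Omega\ \longmapsto\ |\xi\rangle\langle\xi|,
\qquad \xi=f^*_{i_1}(u_1)\dotsm f^*_{i_k}(u_k)|0\rangle .
\end{equation}
We regard $\Hom(\cG_\gamma,\cG_\alpha)$ as a subspace of $\End(\cG)$, by extending operators by zero on $\cG_\gamma^\perp$.

\begin{lemma}\label{lem:matrix}
Under \eqref{eq:ident}, the space $\cF_{\alpha,\beta}$ corresponds to $\Hom(\cG_{\beta^\sharp},\cG_\alpha)$, and $H$ acts by
\begin{equation}\label{eq:HW}
W\mapsto hW+Wh-\sum_kD_kWD_k,\qquad h=K+\frac\kappa2\sum_kD_k^2 .
\end{equation}
Here $\kappa=-1$ in the attractive model and $\kappa=1$ in the repulsive model. The $D_k$ are Hermitian linear combinations of the $X_{xy}$ and the identity, and their span contains all the $q_x$.
\end{lemma}

\begin{proof}
Let $i,j\leq M$. We have $\sum_xa^*_{x,i}a_{x,j}=S^{ij}$. The operator $\sum_xb^*_{x,i}b_{x,j}$ equals $S^{\bar\imath\bar\jmath}$ in the attractive model, and $L\delta_{ij}-S^{\bar\jmath\bar\imath}$ in the repulsive model, where $i<j$ is equivalent to $\bar\jmath<\bar\imath$. So $\cF_{\alpha,\beta}$ consists of the vectors which have highest weight $\alpha$ for the first family of operators and highest weight $\beta^\sharp$ for the second. By \eqref{eq:rules}, the two families act as $W\mapsto s^{ij}W$ and $W\mapsto(s^{ij}W^*)^*$. The conditions thus say that the range of $W$ lies in $\cG_\alpha$ and the range of $W^*$ lies in $\cG_{\beta^\sharp}$.

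In both models the hopping term equals $\sum_{x,y,i}t_{xy}(a^*_{x,i}a_{y,i}+b^*_{x,i}b_{y,i})$. In the repulsive model this is because $t_{xy}\neq0$ implies $\eps_x\eps_y=-1$, whence $c^*_{x,\bar\imath}c_{y,\bar\imath}=b^*_{y,i}b_{x,i}$. As $t$ is symmetric, the hopping term acts by $W\mapsto KW+WK$.

The operator $n_x-M$ acts by $W\mapsto q_xW-\kappa Wq_x$. Write $\kappa U=G^2$ with $G$ real, symmetric and invertible, and put $D_z=\sqrt2\sum_xG_{zx}q_x$ for $z\in\Lambda$. The interaction in \eqref{eq:H} is $\kappa\sum_z\big(\sum_xG_{zx}(n_x-M)\big)^2$, so it acts by
\[
W\mapsto\sum_z\Big(\frac\kappa2\big(D_z^2W+WD_z^2\big)-D_zWD_z\Big).
\]
Each term $-T(m)^2$ in \eqref{eq:extra} contributes one more summand of this form, with $D=\sqrt2\sum_{x,y}m_{xy}X_{xy}$.
\end{proof}

\subsection{Reflection positivity}

For $\alpha,\gamma\in\cP_M$, let $e(\alpha,\gamma)$ be the lowest eigenvalue of \eqref{eq:HW} on $\Hom(\cG_\gamma,\cG_\alpha)$. The non-strict inequality below, and the argument about kernels, are standard parts of Lieb's method \cite{lieb,tian}. Howe duality lets us decide when equality holds.

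\begin{lemma}\label{lem:rp}
The eigenvalue $e(\alpha,\alpha)$ is simple, with an eigenvector $W_\alpha$ which is positive definite on $\cG_\alpha$. If $\alpha\neq\gamma$, then
\[
e(\alpha,\gamma)>\tfrac12\big(e(\alpha,\alpha)+e(\gamma,\gamma)\big).
\]
\end{lemma}

\begin{proof}
Write $\cE$ for the quadratic form of \eqref{eq:HW}. Let $\alpha,\gamma$ be arbitrary, and let $W\in\Hom(\cG_\gamma,\cG_\alpha)$ be a normalised eigenvector for $e(\alpha,\gamma)$. Take a singular value decomposition $W=\sum_iw_i|\xi_i\rangle\langle\eta_i|$ with all $w_i>0$, and put
\[
W'=\sum_iw_i|\xi_i\rangle\langle\xi_i|\in\End(\cG_\alpha),\qquad
W''=\sum_iw_i|\eta_i\rangle\langle\eta_i|\in\End(\cG_\gamma).
\]
Both are normalised. Expanding the traces, the terms containing $h$ cancel and we get
\begin{equation}\label{eq:square}
\cE(W)-\tfrac12\cE(W')-\tfrac12\cE(W'')
=\tfrac12\sum_{k,i,j}w_iw_j\big|\langle\xi_i,D_k\xi_j\rangle-\langle\eta_i,D_k\eta_j\rangle\big|^2 .
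\end{equation}
Hence $e(\alpha,\gamma)\geq\frac12(e(\alpha,\alpha)+e(\gamma,\gamma))$.

Suppose that equality holds, as it does when $\alpha=\gamma$. Then the right-hand side of \eqref{eq:square} vanishes, and $W'$, $W''$ are eigenvectors for $e(\alpha,\alpha)$, $e(\gamma,\gamma)$. In particular,
\begin{equation}\label{eq:eigen}
hW''+W''h-\sum_kD_kW''D_k=e(\gamma,\gamma)W''.
\end{equation}
Let $\zeta\in\cG_\gamma$ satisfy $W''\zeta=0$. Taking the expectation of \eqref{eq:eigen} in $\zeta$ gives $\sum_k\langle D_k\zeta,W''D_k\zeta\rangle=0$, so $W''D_k\zeta=0$ for all $k$. Applying \eqref{eq:eigen} to $\zeta$ then gives $W''h\zeta=0$. The kernel of $W''$ in $\cG_\gamma$ is thus invariant under $h$ and the $D_k$, hence under $K$ and the $q_x$. By Lemma \ref{lem:generate} it is invariant under all $X_{xy}$. Since $\cG_\gamma$ is irreducible and $W''\neq0$, the kernel is trivial. The same applies to $W'$.

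It follows that $J=\sum_i|\xi_i\rangle\langle\eta_i|$ is a unitary map from $\cG_\gamma$ onto $\cG_\alpha$, with $W=JW''$. The vanishing of \eqref{eq:square} says that $J^*D_kJ=D_k$ on $\cG_\gamma$. Multiply the eigenvalue equation for $W$ on the left by $J^*$, and subtract \eqref{eq:eigen}. This leaves
\[
(J^*hJ-h)W''=\big(e(\alpha,\gamma)-e(\gamma,\gamma)\big)W''.
\]
As $W''$ is invertible on $\cG_\gamma$, the operator $J^*KJ-K=J^*hJ-h$ is a scalar there. So $J$ intertwines all $q_z$ and all $[q_z,K]$, and by Lemma \ref{lem:generate} it intertwines all $X_{xy}$. Therefore $\alpha=\gamma$, and $J$ is a scalar by Schur's lemma.

This proves the strict inequality. It also shows that every eigenvector for $e(\alpha,\alpha)$ is a multiple of a positive definite operator. Two such operators are never orthogonal, so the eigenvalue is simple.
\end{proof}

\subsection{Identifying the multiplet}

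To each $\alpha\in\cP_M$ we attach a paired diagram $\hat\alpha\in\cP_N$. In the attractive model, $\hat\alpha=(\alpha_1,\alpha_1,\dotsc,\alpha_M,\alpha_M)$. In the repulsive model, $\hat\alpha$ is the decreasing rearrangement of the $N$ numbers
\[
\varphi(\alpha_i),\quad L-\varphi(\alpha_i)\qquad(1\leq i\leq M),
\qquad\text{where }\varphi(k)=\max\{k,\,L-k,\,|A|\}.
\]
In both models, $\alpha$ and $\alpha^\sharp$ give the same paired diagram. As in \cite{lm2}, we find the quantum numbers of a ground state from its overlap with an explicit state.

\begin{lemma}\label{lem:type}
The vector $W_\alpha\in\cF_{\alpha,\alpha^\sharp}$ lies in the summand $R_{\hat\alpha}\otimes V_{\hat\alpha}$ of \eqref{eq:howe}.
\end{lemma}

\begin{proof}
The orthogonal projections onto the summands of \eqref{eq:howe} commute with $H$ and preserve $\cF_{\alpha,\alpha^\sharp}$. Since $e(\alpha,\alpha)$ is simple, $W_\alpha$ lies in one summand. It suffices to find a vector $\Phi\in R_{\hat\alpha}\otimes V_{\hat\alpha}$ which is not orthogonal to $W_\alpha$.

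Let $u_1,\dotsc,u_L$ be an orthonormal basis of $\RR^\Lambda$. Call a Slater determinant \emph{nested} if each flavour $\sigma$ fills an initial segment $u_1,\dotsc,u_{k_\sigma}$. If $k_1\geq\dots\geq k_N$, such a vector is annihilated by $S^{\sigma\tau}=\sum_jc^*_\sigma(u_j)c_\tau(u_j)$ for $\sigma<\tau$, so it is a highest weight vector. Permuting the flavours, we see that every nested determinant lies in the summand given by the decreasing rearrangement of $(k_\sigma)$. For the same reason, the unit vector
\[
\xi_\alpha=\prod_{i\leq M}\prod_{j\leq\alpha_i}f_i^*(u_j)\,|0\rangle
\]
belongs to $\cG_\alpha$. Thus $\langle\xi_\alpha,W_\alpha\xi_\alpha\rangle>0$. Write $p_{ij}=a_i^*(u_j)b_i^*(u_j)$.

In the attractive model, take any basis and let $\Phi=\prod_{i}\prod_{j\leq\alpha_i}p_{ij}\,\Omega$. This is a nested determinant of type $\hat\alpha$. By \eqref{eq:pairs} it corresponds to $|\xi_\alpha\rangle\langle\xi_\alpha|$, so its inner product with $W_\alpha$ is positive.

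In the repulsive model, enumerate $A=\{x_1,\dotsc,x_{|A|}\}$ and $B=\{y_1,\dotsc,y_{|B|}\}$ arbitrarily. Let $I=\{|B|+1,\dotsc,|A|\}$, and take
\[
u_j=\frac{\delta_{x_j}+\delta_{y_j}}{\sqrt2},\quad
u_{L+1-j}=\frac{\delta_{x_j}-\delta_{y_j}}{\sqrt2}\quad(j\leq|B|),\qquad
u_j=\delta_{x_j}\quad(j\in I).
\]
Multiplication by $\eps$ fixes $u_j$ for $j\in I$, and sends $u_j$ to $u_{L+1-j}$ for $j\notin I$. Hence, if $k\leq|B|$ or $k\geq|A|$, it maps $\{u_1,\dotsc,u_k\}$ onto $\{u_{L-k+1},\dotsc,u_L\}$. Put $k_i=|B|$ if $|B|<\alpha_i<|A|$, and $k_i=\alpha_i$ otherwise. Since $p_{ij}=c_i^*(u_j)c_{\bar\imath}(\eps u_j)$, the vector
\[
\Phi_0=\prod_{i\leq M}\prod_{j\leq k_i}p_{ij}\,\Omega
\]
is a nested determinant in which flavour $i$ fills $k_i$ orbitals and flavour $\bar\imath$ fills $L-k_i$ orbitals. So $\Phi_0$ lies in $R_{\hat\alpha}\otimes V_{\hat\alpha}$, and so does
\[
\Phi=\prod_{i\leq M}\frac{(S^{i\bar\imath})^{\alpha_i-k_i}}{(\alpha_i-k_i)!}\,\Phi_0 .
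\]
Expand $S^{i\bar\imath}=\sum_jc_i^*(u_j)c_{\bar\imath}(u_j)$. All these terms commute and have square zero. If $\alpha_i>k_i$, then $k_i=|B|$ and the terms with $j\notin I$ annihilate $\Phi_0$. The terms with $j\in I$ equal $p_{ij}$. Consequently
\[
\Phi=\sum_{I_1,\dotsc,I_M}\ \prod_{i\leq M}\prod_{j\in I_i}p_{ij}\,\Phi_0,
\]
where $I_i$ runs over the subsets of $I$ of size $\alpha_i-k_i$. By \eqref{eq:pairs}, $\Phi$ corresponds to a sum of operators $|\xi\rangle\langle\xi|$. The choice $I_i=\{k_i+1,\dotsc,\alpha_i\}$ contributes $|\xi_\alpha\rangle\langle\xi_\alpha|$. As $W_\alpha$ is positive semidefinite on $\cG$, its inner product with $\Phi$ is at least $\langle\xi_\alpha,W_\alpha\xi_\alpha\rangle>0$.
\end{proof}

\begin{proposition}\label{prop:key}
For each $\alpha\in\cP_M$, the eigenvalue $E(\hat\alpha)$ of $H$ on $V_{\hat\alpha}$ is simple and equals $e(\alpha,\alpha)$. If $\la\in\cP_N$ and $\alpha,\beta\in\cP_M$ satisfy $c^\la_{\alpha,\beta}>0$, then
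\begin{equation}\label{eq:key}
E(\la)\geq\tfrac12\big(E(\hat\alpha)+E(\hat\beta)\big),
\end{equation}
with equality only if $\la=\hat\alpha=\hat\beta$.
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:rp} and \ref{lem:type}, the lowest eigenvalue $e(\alpha,\alpha)$ of $H$ on $\cF_{\alpha,\alpha^\sharp}$ is simple and is attained in a copy of $V_{\hat\alpha}$. In view of \eqref{eq:branch}, this gives the first claim. It also shows that $E(\la)>e(\alpha,\alpha)$ whenever $\la\neq\hat\alpha$ and $c^\la_{\alpha,\alpha^\sharp}>0$.

Now let $c^\la_{\alpha,\beta}>0$. By \eqref{eq:branch} and Lemmas \ref{lem:matrix} and \ref{lem:rp},
\[
E(\la)\geq e(\alpha,\beta^\sharp)\geq\tfrac12\big(e(\alpha,\alpha)+e(\beta^\sharp,\beta^\sharp)\big)
=\tfrac12\big(E(\hat\alpha)+E(\hat\beta)\big).
\]
Equality in the second step forces $\beta=\alpha^\sharp$, so $\hat\beta=\hat\alpha$. Equality in the first step then forces $\la=\hat\alpha$.
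\end{proof}

\section{Energy levels and ground states}\label{sec:order}

We now derive Theorems \ref{thm:att}, \ref{thm:rep} and \ref{thm:order} from Proposition \ref{prop:key}.

\subsection{Non-zero Littlewood--Richardson coefficients}

We use the following theorem of Klyachko \cite{klyachko} and Knutson and Tao \cite{knutson-tao}; see also \cite{fulton}. For partitions $\alpha,\beta,\la$ with at most $N$ parts, padded with zeros to length $N$, one has $c^\la_{\alpha,\beta}>0$ if and only if some $N\times N$ Hermitian matrices with spectra $\alpha$ and $\beta$ have a sum with spectrum $\la$. Bj\"ornberg, Rosengren and Ryan \cite{brr} applied this criterion to the symmetry sectors of two-block mean-field spin systems. For us, direct sums of $2\times2$ matrices are enough.

Say that a pair of integers $(k',l')$ is a \emph{contraction} of $(k,l)$ if $k'+l'=k+l$ and both $k'$ and $l'$ lie in the closed interval with endpoints $k$ and $l$.

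\begin{lemma}\label{lem:LR}
Divide the $N$ parts of $\la\in\cP_N$ into $M$ pairs, and choose a contraction $(\alpha_i',\beta_i')$ of the $i$th pair. Let $\alpha$ and $\beta$ be the decreasing rearrangements of $(\alpha'_i)$ and $(\beta'_i)$. Then $\alpha,\beta\in\cP_M$ and $c^\la_{\alpha,\beta}>0$.
\end{lemma}

\begin{proof}
Let $(k',l')$ be a contraction of $(k,l)$, where $k,l\geq0$. Conjugating $\operatorname{diag}(k,l)$ by a suitable rotation gives a positive semidefinite matrix with diagonal $(k',l')$. It is the Gram matrix of two vectors $u,u'\in\CC^2$. Then $uu^*$ and $u'u'^*$ have spectra $\{k',0\}$ and $\{l',0\}$, while their sum has the same spectrum $\{k,l\}$ as the Gram matrix. Taking the direct sum over the $M$ pairs gives matrices with spectra $\alpha$ and $\beta$ whose sum has spectrum $\la$.
\end{proof}

\subsection{Ordering of levels: proof of Theorem \ref{thm:order}}

Define the \emph{half} of a paired diagram $\la$ to be $(\la_1,\la_3,\dotsc,\la_{N-1})$ in the attractive model and $(\la_1,\dotsc,\la_M)$ in the repulsive model. Let $\gamma$ be the half of $\mu$. Then $\mu=\hat\gamma$, so the uniqueness statement is contained in Proposition \ref{prop:key}. Put $\cD=\{\la\in\cP_N:\la\trianglerighteq\mu\}$.

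\begin{lemma}\label{lem:descent}
For every $\la\in\cD\setminus\{\mu\}$ there are $\alpha,\beta\in\cP_M$ such that $c^\la_{\alpha,\beta}>0$, both $\hat\alpha$ and $\hat\beta$ belong to $\cD$, and $\hat\alpha\neq\la$.
\end{lemma}

Given the lemma, Proposition \ref{prop:key} shows that
\[
E(\la)>\tfrac12\big(E(\hat\alpha)+E(\hat\beta)\big)\geq\min_{\cD}E
\qquad\text{for all }\la\in\cD\setminus\{\mu\}.
\]
So $\mu$ is the only minimiser of $E$ on the finite set $\cD$, which is the assertion of Theorem \ref{thm:order}.

\begin{proof}[Proof of Lemma \ref{lem:descent}]
For a sequence $\nu$ of length $M$, write $\nu\succeq\gamma$ if $\nu_1+\dots+\nu_j\geq\gamma_1+\dots+\gamma_j$ for all $j\leq M$. In the attractive model we also require equality for $j=M$. This relation is preserved when $\nu$ is rearranged in decreasing order, and it holds for the half of any paired diagram in $\cD$. We claim that
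\begin{equation}\label{eq:inD}
\alpha\in\cP_M,\ \alpha\succeq\gamma\quad\Longrightarrow\quad\hat\alpha\in\cD .
\end{equation}
Let $\Sigma_j$ denote the sum of the first $j$ parts of a diagram. In the attractive model, $\Sigma_{2j}(\hat\alpha)=2\Sigma_j(\alpha)$ and $\Sigma_{2j-1}(\hat\alpha)=\Sigma_{j-1}(\alpha)+\Sigma_j(\alpha)$, which gives \eqref{eq:inD}. In the repulsive model, $\Sigma_j(\hat\alpha)\geq\Sigma_j(\alpha)\geq\Sigma_j(\mu)$ for $j\leq M$, because $\varphi(k)\geq k$. The remaining conditions follow because all paired diagrams satisfy $\Sigma_{N-j}=\Sigma_j+(M-j)L$ for $0\leq j\leq M$.

\emph{Case 1: $\la$ is not paired.} Then $\hat\alpha\neq\la$ for every $\alpha$.

In the attractive model, let $m_j=\frac12\Sigma_{2j}(\la)$ for $0\leq j\leq M$, and put
\[
\alpha_j'=\lceil m_j\rceil-\lceil m_{j-1}\rceil,\qquad
\beta_j'=\lfloor m_j\rfloor-\lfloor m_{j-1}\rfloor .
\]
Then $\alpha'_j+\beta'_j=\la_{2j-1}+\la_{2j}$ and $|\alpha_j'-\beta_j'|\leq1$, so $(\alpha_j',\beta_j')$ is a contraction of $(\la_{2j-1},\la_{2j})$. Since $\la\trianglerighteq\mu$, the number $m_j$ is at least the integer $\Sigma_j(\gamma)$, with equality for $j=M$. Hence $\alpha'\succeq\gamma$ and $\beta'\succeq\gamma$. Now apply Lemma \ref{lem:LR} and \eqref{eq:inD}.

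In the repulsive model, take $\alpha=(\la_1,\dotsc,\la_M)$ and $\beta=(\la_{M+1},\dotsc,\la_N)$. Then $c^\la_{\alpha,\beta}>0$ by Lemma \ref{lem:LR}, and $\alpha\succeq\gamma$. The last $j$ parts of $\la$ have sum at most that of the last $j$ parts of $\mu$, namely $jL-\Sigma_j(\gamma)$. So $\beta^\sharp\succeq\gamma$. By \eqref{eq:inD}, both $\hat\alpha$ and $\hat\beta$ lie in $\cD$.

\emph{Case 2: $\la$ is paired.} Let $\nu$ be its half, so that $\nu\succeq\gamma$ and $\nu\neq\gamma$.

Suppose first that $\nu_k\geq\gamma_k$ for all $k$. This can happen only in the repulsive model. As $\gamma_k\geq L/2$, the pair $(\gamma_k,L-\gamma_k)$ is a contraction of $(\nu_k,L-\nu_k)$. By Lemma \ref{lem:LR} we may take $\alpha=\gamma$ and $\beta=\gamma^\sharp$, and then $\hat\alpha=\hat\beta=\mu$.

Otherwise, let $j$ be the first index with $\nu_j<\gamma_j$. Since $\nu\succeq\gamma$, there is $i<j$ with $\nu_i>\gamma_i$, and
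\[
\nu_i-1\geq\gamma_i\geq\gamma_j\geq\nu_j+1 .
\]
Replace $\nu_i,\nu_j$ by $\nu_i-1,\nu_j+1$, and let $\rho\in\cP_M$ be the decreasing rearrangement of the result. For $i\leq k<j$ we have $\Sigma_k(\nu)\geq\Sigma_k(\gamma)+1$, so $\rho\succeq\gamma$, and $\hat\rho\in\cD$ by \eqref{eq:inD}. The half of $\hat\rho$ is $\rho$; in the repulsive model this uses that all parts of $\rho$ are at least $|A|$. Also $\rho\neq\nu$, since the sum of the squares has decreased. Thus $\hat\rho\neq\la$.

It remains to arrange that $\hat\alpha=\hat\beta=\hat\rho$ in Lemma \ref{lem:LR}. In the attractive model, use the contractions
\[
(\nu_i,\nu_j)\to(\nu_i-1,\nu_j+1),\qquad(\nu_j,\nu_i)\to(\nu_j+1,\nu_i-1),
\]
and keep the pairs $(\nu_k,\nu_k)$ for $k\neq i,j$. This gives $\alpha=\beta=\rho$. In the repulsive model, use
\[
(\nu_i,\nu_j)\to(\nu_i-1,\nu_j+1),\qquad(L-\nu_j,L-\nu_i)\to(L-\nu_j-1,L-\nu_i+1),
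\]
and keep the pairs $(\nu_k,L-\nu_k)$ for $k\neq i,j$. Each of $\alpha$ and $\beta$ is then obtained from $\rho$ by replacing some parts $l$ with $L-l$ and reordering. Since $\varphi(l)=\varphi(L-l)$, we get $\hat\alpha=\hat\beta=\hat\rho$.
\end{proof}

\subsection{Ground states: proofs of Theorems \ref{thm:att} and \ref{thm:rep}}

\begin{proof}[Proof of Theorem \ref{thm:att}]
Let $\mu\in\cP_N$ have $r$ parts equal to $q+1$ and $N-r$ parts equal to $q$. Every $\la\in\cP_N$ with $|\la|=n$ dominates $\mu$. Since $n$ and $N$ are even, so is $r$, and hence $\mu$ is paired. By Theorem \ref{thm:order}, the ground states form one multiplet of type $\mu$. Finally, $R_\mu\cong\det^q\otimes\bigwedge^r\CC^N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rep}]
The diagram $\mu^0$ in \eqref{eq:mu0} is paired, with half $(|A|,\dotsc,|A|)$. By \eqref{eq:inD} with $\mu=\mu^0$, every paired diagram dominates it. Let $\la\in\cP_N$ be arbitrary, and let $\alpha$ and $\beta$ consist of its first $M$ and its last $M$ parts. Lemma \ref{lem:LR}, Proposition \ref{prop:key} and Theorem \ref{thm:order} give
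\[
E(\la)\geq\tfrac12\big(E(\hat\alpha)+E(\hat\beta)\big)\geq E(\mu^0).
\]
Equality throughout requires $\la=\hat\alpha=\hat\beta=\mu^0$. By Theorem \ref{thm:order}, only one multiplet of this type has energy $E(\mu^0)$.
\end{proof}

\section{Correlations, the continuum, and odd $N$}

\subsection{Spin correlations: proof of Theorem \ref{thm:ferri}}

Let $\omega$ be the state given by the normalised trace over the ground state multiplet. It is $\Un(N)$-invariant, so
\[
(Y,Z)\mapsto\sum_{\sigma,\tau,\sigma',\tau'}Y_{\sigma\tau}Z_{\sigma'\tau'}\,\omega\big(S_x^{\sigma\tau}S_y^{\sigma'\tau'}\big)
\]
is an invariant bilinear form on $\mathfrak{sl}_N$. It therefore equals $C_{xy}\tr(YZ)$ for a constant $C_{xy}$. Summing over a pair of dual bases gives $\langle\mathbf S_x\cdot\mathbf S_y\rangle=(N^2-1)C_{xy}$. Taking off-diagonal matrix units gives $\omega(Q)=M^2C_{xy}$, where
\[
Q=\sum_{i,j\leq M}S_x^{i\bar\jmath}S_y^{\bar\jmath i}
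=\eps_x\eps_y\Big(\sum_ia^*_{x,i}a_{y,i}\Big)\Big(\sum_jb^*_{x,j}b_{y,j}\Big).
\]
It is thus enough to show that $\eps_x\eps_y\,\omega(Q)>0$.

Split the ground state multiplet into orthogonal irreducible components for $\Un(M)\times\Un(M)$. The operator $Q$ commutes with this group. Hence $\omega(Q)$ is an average, with positive weights, of the expectations of $Q$ in the highest weight vectors of the components. Such a vector lies in some $\cF_{\alpha,\beta}$ and has the lowest energy in all of $\cF$. By Lemma \ref{lem:rp} we must have $\beta^\sharp=\alpha$, and the vector is a multiple of $W_\alpha$. By \eqref{eq:rules}, $Q$ acts as $W\mapsto\eps_x\eps_yX_{xy}WX_{xy}^*$. Therefore
\[
\eps_x\eps_y\langle W_\alpha,QW_\alpha\rangle=\tr\big(W_\alpha X_{xy}W_\alpha X_{xy}^*\big)
=\big\|W_\alpha^{1/2}X_{xy}W_\alpha^{1/2}\big\|^2\geq0,
\]
with equality only if $X_{xy}$ vanishes on $\cG_\alpha$.

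The $\Un(N)$-highest weight vector of the multiplet gives a component with $\alpha=(|A|,\dotsc,|A|)$. Choose a set of $|A|$ sites which contains $y$ and, if $x\neq y$, does not contain $x$. This is possible since $1\leq|A|\leq L-1$. The state in which all $M$ flavours fill this set lies in $\cG_\alpha$ and is not annihilated by $X_{xy}$. Hence $\eps_x\eps_y\langle\mathbf S_x\cdot\mathbf S_y\rangle>0$, and the inequality in \eqref{eq:ferri} follows.

Finally, $\sum_{x,y}\mathbf S_x\cdot\mathbf S_y$ is the quadratic Casimir operator of $\SU(N)$. Its value on $R_{\mu^0}$ is
\[
\sum_{\sigma=1}^N\big(\mu^0_\sigma-\tfrac L2\big)^2+\sum_{\sigma=1}^N(N+1-2\sigma)\mu^0_\sigma
=\frac{Ns^2}4+\frac{N^2s}4 ,
\]
which is the equality in \eqref{eq:ferri}. \qed

\subsection{The continuum: proof of Theorem \ref{thm:wigner}}

Let $\Psi$ be a unit vector of type $\la$ in $\bigwedge^n(C_c^\infty(\RR^d)\otimes\CC^N)$. It belongs to $\bigwedge^n(\mathfrak h\otimes\CC^N)$ for some space $\mathfrak h$ spanned by real orthonormal functions $g_1,\dotsc,g_L\in C_c^\infty(\RR^d)$, with $L\geq2$. We use these functions as the sites of a lattice model. Then $\la\in\cP_N$, and $\mu\in\cP_N$ because $\mu_1\leq\la_1$.

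The one-body part of \eqref{eq:cont} has a real symmetric matrix $t^0$ in this basis. The two-body matrix elements are
\[
w_{xy,x'y'}=\iint g_x(z)g_y(z)\,w(z-z')\,g_{x'}(z')g_{y'}(z')\,dz\,dz' .
\]
They form a real symmetric matrix indexed by the pairs $xy$ and $x'y'$. It is negative semidefinite by \eqref{eq:negdef}, and it is unchanged when $x$ and $y$ are exchanged. Its spectral decomposition therefore has the form
\[
w_{xy,x'y'}=-2\sum_km^{(k)}_{xy}m^{(k)}_{x'y'}
\]
with real symmetric matrices $m^{(k)}$. If $m_j$ denotes $m$ acting on the $j$th particle, then $2\sum_{j<l}m_jm_l=T(m)^2-T(m^2)$. So on $\bigwedge^n(\mathfrak h\otimes\CC^N)$, the energy is the expectation of
\[
H_0=T\Big(t^0+\sum_k(m^{(k)})^2\Big)-\sum_kT(m^{(k)})^2 .
\]
For all small $\delta>0$, the operator
\[
H_\delta=H_0+\delta\sum_{x\neq y}T_{xy}-\delta\sum_x(n_x-M)^2
\]
has non-zero hopping between every pair of sites. It is thus an attractive Hamiltonian with an additional term \eqref{eq:extra}, for which we have proved Theorem \ref{thm:order}. Letting $\delta\to0$ gives $E(\la)\geq E(\mu)$ for $H_0$. The energy of $\Psi$ is at least $E(\la)$, and $E(\mu)\geq E_{\mathrm c}(\mu)$. Taking the infimum over $\Psi$ finishes the proof. \qed

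\subsection{Odd $N$: proof of Proposition \ref{prop:odd}}\label{sec:odd}

We exhibit two anticommuting symmetries, a mechanism known from lattice Majorana fermions \cite{hhg}. Let $\pi$ be the reflection of the grid in a diagonal. It preserves both sublattices. It is a product of $\ell(\ell-1)/2$ transpositions, so it is an odd permutation. Define unitaries $P$ and $C$ on $\cF$ by
\[
Pc_{x,\sigma}P^{-1}=c_{\pi(x),\sigma},\qquad Cc_{x,\sigma}C^{-1}=\eps_xc^*_{x,\sigma},
\]
where $P$ fixes the vacuum and $C$ sends the vacuum to the completely filled state. Both commute with $H$, and both preserve the subspace with $NL/2$ particles.

The products $PC$ and $CP$ induce the same automorphism of the fermion algebra, so they are proportional. On the filled state, $P$ acts as $\operatorname{sgn}(\pi)^N=-1$. Applying both products to the vacuum therefore gives $PC=-CP$.

Every eigenspace of $H$ at particle number $NL/2$ is invariant under $P$, $C$ and $\Un(N)$. If it were a single multiplet, then $P$, which commutes with $\Un(N)$, would act on it as a non-zero scalar. This contradicts $PC=-CP$. \qed

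\begin{thebibliography}{99}

\bibitem{brr} J. E. Bj\"ornberg, H. Rosengren and K. Ryan, \emph{Heisenberg models and Schur--Weyl duality}, Adv. Appl. Math. 151 (2023), 102572.

\bibitem{bcf} J. Z. Boretsky, J. R. Cohn and J. K. Freericks, \emph{Spin and pseudospin towers of the Hubbard model on a bipartite lattice}, arXiv:1712.02694.

\bibitem{bn} T. Botzung and P. Nataf, \emph{Exact diagonalization of $\SU(N)$ Fermi--Hubbard models}, Phys. Rev. Lett. 132 (2024), 153001.

\bibitem{cls} J.-W. Chen, D. Lee and T. Sch\"afer, \emph{Inequalities for light nuclei in the Wigner symmetry limit}, Phys. Rev. Lett. 93 (2004), 242302.

\bibitem{fulton} W. Fulton, \emph{Eigenvalues, invariant factors, highest weights, and Schubert calculus}, Bull. Amer. Math. Soc. 37 (2000), 209--249.

\bibitem{gorshkov} A. V. Gorshkov et al., \emph{Two-orbital $\SU(N)$ magnetism with ultracold alkaline-earth atoms}, Nature Phys. 6 (2010), 289--295.

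\bibitem{hakobyan} T. Hakobyan, \emph{Ordering of energy levels for extended $\SU(N)$ Hubbard chain}, SIGMA 6 (2010), 024.

\bibitem{howe} R. Howe, \emph{Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond}, in: The Schur Lectures (1992), Israel Math. Conf. Proc. 8 (1995), 1--182.

\bibitem{hhg} T. H. Hsieh, G. B. Hal\'asz and T. Grover, \emph{All Majorana models with translation symmetry are supersymmetric}, Phys. Rev. Lett. 117 (2016), 166802.

\bibitem{hubbard} J. Hubbard, \emph{Electron correlations in narrow energy bands}, Proc. Roy. Soc. London A 276 (1963), 238--257.

\bibitem{kt} H. Katsura and A. Tanaka, \emph{Nagaoka states in the $\SU(n)$ Hubbard model}, Phys. Rev. A 87 (2013), 013617.

\bibitem{klyachko} A. A. Klyachko, \emph{Stable bundles, representation theory and Hermitian operators}, Selecta Math. 4 (1998), 419--445.

\bibitem{knutson-tao} A. Knutson and T. Tao, \emph{The honeycomb model of $\mathrm{GL}_n(\CC)$ tensor products I: proof of the saturation conjecture}, J. Amer. Math. Soc. 12 (1999), 1055--1090.

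\bibitem{lee} D. Lee, \emph{Spectral convexity for attractive $\SU(2N)$ fermions}, Phys. Rev. Lett. 98 (2007), 182501.

\bibitem{lieb} E. H. Lieb, \emph{Two theorems on the Hubbard model}, Phys. Rev. Lett. 62 (1989), 1201--1204; erratum, ibid., 1927.

\bibitem{lm1} E. H. Lieb and D. Mattis, \emph{Theory of ferromagnetism and the ordering of electronic energy levels}, Phys. Rev. 125 (1962), 164--172.

\bibitem{lm2} E. H. Lieb and D. Mattis, \emph{Ordering energy levels of interacting spin systems}, J. Math. Phys. 3 (1962), 749--751.

\bibitem{macdonald} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem{nzz} W. Nie, D. Zhang and W. Zhang, \emph{Ferromagnetic ground state of the $\SU(3)$ Hubbard model on the Lieb lattice}, arXiv:1607.08618.

\bibitem{shen} S.-Q. Shen, \emph{Strongly correlated electron systems: spin-reflection positivity and some rigorous results}, Int. J. Mod. Phys. B 12 (1998), 709--779.

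\bibitem{sqt} S.-Q. Shen, Z.-M. Qiu and G.-S. Tian, \emph{Ferrimagnetic long-range order of the Hubbard model}, Phys. Rev. Lett. 72 (1994), 1280--1282.

\bibitem{taie} S. Taie, R. Yamazaki, S. Sugawa and Y. Takahashi, \emph{An $\SU(6)$ Mott insulator of an atomic Fermi gas realized by large-spin Pomeranchuk cooling}, Nature Phys. 8 (2012), 825--830.

\bibitem{tk} K. Tamura and H. Katsura, \emph{Ferromagnetism in $d$-dimensional $\SU(n)$ Hubbard models with nearly flat bands}, J. Stat. Phys. 182 (2021), 16.

\bibitem{tian} G.-S. Tian, \emph{Lieb's spin-reflection-positivity method and its applications to strongly correlated electron systems}, J. Stat. Phys. 116 (2004), 629--680.

\bibitem{vip} P. Van Isacker and S. Pittel, \emph{Symmetries and deformations in the spherical shell model}, arXiv:1601.02837.

\bibitem{wigner} E. Wigner, \emph{On the consequences of the symmetry of the nuclear Hamiltonian on the spectroscopy of nuclei}, Phys. Rev. 51 (1937), 106--119.

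\bibitem{wz} C. Wu and S.-C. Zhang, \emph{Sufficient condition for absence of the sign problem in the fermionic quantum Monte Carlo algorithm}, Phys. Rev. B 71 (2005), 155115.

\bibitem{yk} H. Yoshida and H. Katsura, \emph{Rigorous results on the ground state of the attractive $\SU(N)$ Hubbard model}, Phys. Rev. Lett. 126 (2021), 100201.

\end{thebibliography}

\end{document}
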